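\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inv}{^{-1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\title{Proper Geodesic Coarse Groups Are Euclidean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A coarse group is a space with a product that satisfies the group axioms up to bounded error. We classify the coarse groups whose underlying space is proper and geodesic: each one is quasi-isometric to some $\R^n$, by a map that turns the product into addition up to bounded error. This solves the large-scale analogue of Hilbert's fifth problem for these spaces, with no assumption on growth, dimension or commutativity.
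\end{abstract}

\maketitle

\section{Introduction}

A \textit{coarse group law} on a metric space $(X,d)$ consists of a point $e$, a product $(x,y)\mapsto xy$ and an inversion $x\mapsto x\inv$ such that
\[ d(xy,x'y')\le \rho\bigl(d(x,x')+d(y,y')\bigr) \]
for some non-decreasing function $\rho$, and such that the distances
\[ d\bigl((xy)z,x(yz)\bigr),\quad d(ex,x),\quad d(xe,x),\quad d(xx\inv,e),\quad d(x\inv x,e) \]
are bounded independently of $x,y,z$. The law is \textit{commutative} if $d(xy,yx)$ is bounded as well. A space with such a law is a \textit{coarse group}, that is, a group object in the coarse category. Examples include Banach spaces, groups with bi-invariant metrics, and all spaces quasi-isometric to these. The general theory is developed in the monograph of Leitner and Vigolo \cite{LV}.

The spaces of main interest in geometric group theory are proper and geodesic. Among them, the only known coarse groups are the Euclidean spaces, up to isomorphism. Deciding whether there are others is the large-scale counterpart of Hilbert's fifth problem, with properness in the role of local compactness and geodesics in the role of connectedness. As far as we know, this problem has been open even for commutative laws. Our main result solves it.

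\begin{Theorem}\label{thm:main}
Let $X$ be a proper geodesic metric space with a coarse group law. Then there are an integer $n\ge0$ and a quasi-isometry $\psi:X\to\R^n$ such that
\[ \sup_{x,y\in X}\bigl|\psi(xy)-\psi(x)-\psi(y)\bigr|<\infty. \]
\end{Theorem}

Equivalently, every coarse group that is coarsely equivalent to a connected graph of bounded degree is isomorphic, as a coarse group, to some $\Z^n$.

The difficulty is already visible when one tries to bound the growth of a commutative coarse group. In an abelian group one sorts the letters of a word, and finds that there are only polynomially many sums of length $n$. In a coarse group each use of an axiom creates an error. Rearranging $n$ terms by associativity and commutativity takes on the order of $n\log n$ moves, by a counting argument of Sleator, Tarjan and Thurston \cite{STT}. Thus the errors made while sorting have room to store all the information that sorting was meant to remove. Nevertheless the expected conclusion holds.

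\begin{Theorem}\label{thm:growth}
A connected graph of bounded degree with a commutative coarse group law has subexponential growth.
\end{Theorem}

To prove Theorem \ref{thm:growth}, we bound the \textit{entropy} of the accumulated error instead of its size. The tool is the following inequality, which involves no geometry. We write $[m]=\{1,\dots,m\}$, and $x_S$ for the restriction of a tuple $x$ to $S\subset[m]$.

\begin{Theorem}\label{thm:entropy}
For all $m,M$ there is a $K$ with the following property. Let $x_1,\dots,x_m$ be independent finitely supported random variables, and let $f$ be a function of $x=(x_1,\dots,x_m)$ with at most $M$ values. Suppose that for every $S\subset[m]$ there is a function $g_S$ of $x_S$ with at most $M$ values, and that
\[ H(f\mid g_S,g_{S^c})\le\Delta\qquad\text{for all }S\subset[m]. \]
Then there are functions $\chi_i$ of $x_i$, each with at most $K$ values, such that
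\[ H(f\mid\chi_1,\dots,\chi_m)\le 2\Delta+1. \]
\end{Theorem}

What matters is that the factor $2$ does not depend on $m$, and that $K$ does not depend on the distributions of the $x_i$.

A finitely generated group quasi-isometric to $\R^n$ is virtually $\Z^n$ \cite{Gromov,Pansu}, so Theorem \ref{thm:main} has the following consequence. The law in it need not be related to the multiplication of the group.

\begin{Corollary}
The Cayley graph of a finitely generated group $\Gamma$ carries a coarse group law if and only if $\Gamma$ is virtually abelian.
\end{Corollary}

\noindent\textbf{Proof outline.} Suppose first that the law is commutative, and that $X$ grows exponentially. We show that nearly all the growth is accounted for by sums $Z$ of independent random letters. Two independent random words are almost permutations of one another. By Theorem \ref{thm:entropy}, the difference $Z-Z'$ of their sums carries little information beyond that permutation, and the permutation carries about as much information as one word. The sum $Z+Z'$, on the other hand, carries as much information as two words. This contradicts Ruzsa's sum-difference inequality and proves Theorem \ref{thm:growth}.

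Once growth is subexponential, sorting becomes cheap. The asymptotic cones are then Lie groups, and we deduce Theorem \ref{thm:main} for commutative laws. For a general law, we construct a central coarse subgroup that coarsely contains all commutators. Its identity component is Euclidean by the commutative case, and this forces commutators to be bounded.

\subsection{Earlier work}

Our framework is that of \cite{LV}, which is the closest earlier work. Coarse structures on genuine groups were studied in \cite{PP,DZ}, among other places. When the law is the actual multiplication of a finitely generated group, Theorem \ref{thm:main} is classical. The multiplication is then controlled exactly when conjugacy classes are finite \cite[Proposition 1.16]{DZ}, and a finitely generated group with finite conjugacy classes has finite commutator subgroup by Schur's theorem.

The structure theory of approximate groups \cite{BGT,Hrushovski} applies to subsets of an ambient group, and so uses exact associativity. Gowers and Long \cite{GL} pass from partially associative operations to approximate subgroups of metric groups. In our setting no ambient group that sees the large-scale geometry is available at the outset. Indeed, Leitner and Vigolo conjectured in \cite{LV} that some coarse groups do not come from any genuine group. By Theorem \ref{thm:main}, no such example is proper and geodesic.

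Several of our tools are adapted from elsewhere. The proof of Theorem \ref{thm:entropy} combines the argument for Shearer's inequality \cite{CGFS} with a finite form of the conditional independence behind the Aldous--Hoover theorem \cite{Aldous}. We obtain the latter by conditioning on random samples, as in \cite{RT}, and by an entropy increment, as in \cite{TaoReg}. We also use the routing networks of Bene\v{s} \cite{Benes} and the entropic sum-difference inequality \cite{Ruzsa,TaoEnt}. Passing to a locally compact limit and applying the solution of Hilbert's fifth problem is Gromov's strategy from \cite{Gromov}.

\subsection{Sharpness of the hypotheses}

Infinite-dimensional Banach spaces show that properness is needed in Theorem \ref{thm:main}. The half-line shows that inverses are needed. To see that geodesics are needed, consider $\bigoplus_{i\ge1}A_5$, and let the distance between two elements be the last index at which they differ. This metric is proper and bi-invariant, but the law is not commutative.

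Theorem \ref{thm:main} says nothing about a bounded space, and we do not prove a uniform version.

\begin{question}
Consider finite connected graphs with coarse group laws, with the degree, the function $\rho$ and the error bounds fixed. If their diameters tend to infinity, do the rescaled graphs subconverge to a torus?
\end{question}

\subsection{Overview of the paper}

Section \ref{sec:prelim} reduces the problem to graphs and collects the rules for computing with errors. Section \ref{sec:entropy} proves Theorem \ref{thm:entropy}, and can be read on its own. Section \ref{sec:growth} proves Theorem \ref{thm:growth}. Section \ref{sec:abelian} proves Theorem \ref{thm:main} for commutative laws, and Section \ref{sec:commutators} removes the commutativity assumption.

\section{Coarse group laws on graphs}\label{sec:prelim}

\subsection{A roughly invariant metric}

A coarse group law can be transported along any quasi-isometry, and the conclusion of Theorem \ref{thm:main} is unaffected. We use this to replace $X$ by a graph.

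\begin{lemma}
A proper geodesic space with a coarse group law is quasi-isometric to a connected graph of bounded degree.
\end{lemma}

\begin{proof}
Given $r$, the points $x\inv y$ with $d(x,y)\le r$ form a bounded set. Cover it by $k(r)$ unit balls with centers $z_i$. Since $y$ is boundedly close to $x(x\inv y)$, there is a constant $s$, independent of $r$ and $x$, such that the $s$-balls about the points $xz_i$ cover the $r$-ball about $x$. A maximal $(2s+1)$-separated set therefore has at most $k(r)$ points in any $r$-ball. Join two of its points when their distance is at most $3(2s+1)$.
\end{proof}

From now on, $X$ is the vertex set of a connected graph of bounded degree, with graph metric $\delta$ and a coarse group law. \textit{Implied constants in $O(\cdot)$ depend only on this graph and this law.} We write $x\approx y$ if $\delta(x,y)=O(1)$.

The product is Lipschitz for $\delta$, because it moves edges a bounded distance. Hence
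\[ d(x,y)=\max\Bigl\{\delta(x,y),\ \sup_{g,g'\in X}\delta\bigl((gx)g',(gy)g'\bigr)\Bigr\} \]
is an integer-valued metric, and $\delta\le d\le L\delta$ for some integer $L\ge1$. Distances refer to $d$ unless we say otherwise. We put $\|x\|=d(e,x)$ and $B(r)=\{x:\|x\|\le r\}$. Any ball of radius $r$ has $\exp O(r+1)$ points.

\begin{lemma}\label{lem:invariant}
Each of $d(ax,ay)$, $d(xa,ya)$, $d(x\inv,y\inv)$ and $\|x\inv y\|$ equals $d(x,y)+O(1)$.
\end{lemma}

\begin{proof}
We have $(g(ax))g'\approx((ga)x)g'$ and $ax\approx(ax)e$, so $d(ax,ay)\le d(x,y)+O(1)$. Similarly $(g(xa))g'\approx(gx)(ag')$ and $xa\approx(ex)a$, so $d(xa,ya)\le d(x,y)+O(1)$. Multiplying by $a\inv$ gives the reverse inequalities, and the claim about $\|x\inv y\|$ follows. For inverses, multiply by $x$ on the left and by $y$ on the right.
\end{proof}

Consequently, a computation that is valid in groups can be copied in $X$ with error $O(1)$, provided that it has a bounded number of steps. We omit brackets in such computations. Products with many factors need more care.

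\subsection{Long sums}

In this subsection the law is commutative. We write it additively, with $0=e$. For a word $w=(w_1,\dots,w_n)\in X^n$, let
\[ T(w)=(\cdots((w_1+w_2)+w_3)+\cdots)+w_n, \]
and let $T$ of the empty word be $0$. We write $kx$ for $T(x,\dots,x)$ with $k$ terms, and $(-k)x=k(-x)$. For integers $r\ge1$ put
\[ A(r)=\{y-x:\delta(x,y)\le r\}. \]
This is a finite set, and its elements have norm $O(r)$.

\begin{lemma}\label{lem:sums}
Let $w,w'\in X^n$.
\begin{enumerate}
\item $d(T(w),T(w'))\le\sum_i d(w_i,w'_i)+O(n)$.
\item Every bracketing of $w_1+\dots+w_n$ is within $O(n)$ of $T(w)$.
\item For every $S\subset[n]$, the point $T(w_S)+T(w_{S^c})$ is within $O(n)$ of $T(w)$.
\item Permuting the letters of $w$ changes $T(w)$ by $O(n^2)$.
\item For a rectangular array with $n$ entries, the sum of the row sums is within $O(n)$ of the sum of the column sums.
\item Every element of $A(nR)$ is within $O(n)$ of $T(u)$ for some $u\in A(R)^n$.
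\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow by induction on $n$, each new letter adding $O(1)$ to the error. For (4), use (3) to move one letter at a time to the end of the word.

For (2), let $u$ be a bracketing. We claim that for every $g$, the distance from $g+u$ to $T(g,w_1,\dots,w_n)$ is $O(n-1)$. If $u=u_1+u_2$, then $g+u\approx(g+u_1)+u_2$. Apply the inductive hypothesis to $u_1$ and then to $u_2$. The two errors add, with an extra $O(1)$. This proves the claim, and we take $g=0$.

For (5), suppose the rows have length $k$. With two rows, induction on $k$ gives an error $O(k)$, since $(a+b)+(a'+b')\approx(a+a')+(b+b')$. In general, add the rows one at a time to a row of partial column sums, at a cost $O(k)$ each.

For (6), choose points $x=p_0,\dots,p_n=y$ with $\delta(p_{i-1},p_i)\le R$, and let $u_i=p_i-p_{i-1}$. Then $(p_{i-1}-x)+u_i\approx p_i-x$ for each $i$.
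\end{proof}

\subsection{Entropy}

All random variables are finitely supported. We use the standard properties of Shannon entropy $H$ and mutual information $I$, for which see \cite{CT}. If $Z,Z'$ take values in $X$, then
\begin{equation}\label{eq:gibbs}
H(Z\mid Z')=O\bigl(\E\,d(Z,Z')+1\bigr).
\end{equation}
Indeed, for a large constant $\lambda$, the sum $\sum_z\exp(-\lambda d(z,z'))$ is bounded independently of $z'$. Now apply Gibbs' inequality with these weights.

\section{Proof of Theorem \ref{thm:entropy}: functions that split along every cut}\label{sec:entropy}

A \textit{complex} will mean a family of subsets of $[m]$ that is closed under taking subsets. For a complex $\cD$, let
\[ F_K(\cD)=\min H\bigl(f\mid (u_E)_{E\in\cD}\bigr), \]
where the minimum is over all choices of functions $u_E$ of $x_E$ with at most $K$ values. This number lies in $[0,\log M]$, and it is non-increasing in both $K$ and $\cD$. The main point is that adding a set to a complex helps at least as much when the complex is larger.

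\begin{lemma}\label{lem:supermodular}
For all $m$, $K$ and $\eta>0$ there is a $K'\ge K$ with the following property. Let $\cC\subset\cD$ be complexes, and let $E\notin\cD$ be a set whose proper subsets all lie in $\cC$. Then
\[ F_{K'}(\cC)+F_{K'}(\cD\cup\{E\})\le F_K(\cC\cup\{E\})+F_K(\cD)+\eta. \]
\end{lemma}

\begin{proof}
Let $(Z,u)$ attain $F_K(\cC\cup\{E\})$, where $u$ is the function attached to $E$ and $Z$ is the tuple of the other functions. Let $U$ attain $F_K(\cD)$. Then $V=(Z,U)$ has at most $2^{m+1}$ components, and each depends only on $x_{E'}$ for some $E'\in\cD$.

Let $y_1,y_2,\dots$ be copies of $x_{E^c}$, independent of each other and of $x$. Put $V_i=V(x_E,y_i)$ and $k=\lceil\eta\inv\log K\rceil$. By the chain rule,
\[ \sum_{j=0}^{k} I\bigl(u;\,V_{j+1},y_{j+1}\bigm|(V_i,y_i)_{i\le j}\bigr)\le H(u)\le\log K. \]
So one term, say the one with index $j$, is at most $\eta$. Replacing $y_{j+1}$ by $x_{E^c}$ does not change the joint distribution, and hence $I(u;V\mid(V_i,y_i)_{i\le j})\le\eta$. This quantity is an average over the values of $y_1,\dots,y_j$. Fix values at which it is at most $\eta$. Then $W=(V_1,\dots,V_j)$ is a function of $x_E$, and $I(u;Z,U\mid W)\le\eta$.

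Put $Z'=(Z,W)$. Then $I(u;U\mid Z')\le\eta$, so $I(u;f\mid Z')\le I(u;f\mid Z',U)+\eta$. Written out in entropies, this gives
\begin{align*}
H(f\mid Z')+H(f\mid Z',U,u)&\le H(f\mid Z',u)+H(f\mid Z',U)+\eta\\
&\le F_K(\cC\cup\{E\})+F_K(\cD)+\eta.
\end{align*}
Each component of $W$ depends only on $x_{E\cap E'}$ for some $E'\in\cD$. As $E\notin\cD$, the set $E\cap E'$ is a proper subset of $E$, so it lies in $\cC$. Group together the components attached to the same set. Then $Z'$ is a competitor for $F_{K'}(\cC)$, and $(Z',U,u)$ is one for $F_{K'}(\cD\cup\{E\})$, with $K'=K^{(k+1)2^{m+1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $\eta=1/(6\cdot2^m)$. Put $K_0=M$, and let $K_{i+1}=K_i'$ be given by Lemma \ref{lem:supermodular}. The sum of $F_{K_i}(\cD)$ over all complexes is non-increasing in $i$, and lies in $[0,2^{2^m}\log M]$. So for some $i$ bounded in terms of $m$ and $M$, it drops by at most $\eta$ from $i$ to $i+1$. Write $F=F_{K_i}$. For $\cC,\cD,E$ as in the lemma, we get
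\begin{equation}\label{eq:super}
F(\cC)-F(\cC\cup\{E\})\le F(\cD)-F(\cD\cup\{E\})+3\eta.
\end{equation}

List the subsets of $[m]$ with at least two elements as $E_1,\dots,E_p$, in order of increasing size. Let $\cC_j$ consist of $E_1,\dots,E_j$ and all sets with at most one element. For $S\subset[m]$, let $\cU_S\supset\cC_0$ consist of the subsets of $S$ and the subsets of $S^c$. Since $K_i\ge M$, we have $F(\cC_p)=0$ and $F(\cU_S)\le\Delta$. By \eqref{eq:super},
\[ \Delta\ge\sum_{j=1}^p\bigl(F(\cU_S\cup\cC_{j-1})-F(\cU_S\cup\cC_j)\bigr)\ge\sum_{j:\,E_j\notin\cU_S}\bigl(F(\cC_{j-1})-F(\cC_j)\bigr)-3\eta p. \]
Now choose $S$ uniformly at random. Each $E_j$ meets both $S$ and $S^c$ with probability at least $1/2$, and each difference on the right is non-negative. Taking expectations gives $\Delta\ge\frac12F(\cC_0)-\frac12$, which is the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:growth}: commutative laws have subexponential growth}\label{sec:growth}

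In this section the law is commutative. Every element of $A(r+s)$ is within $O(1)$ of $A(r)+A(s)$. Hence $|A(r+s)|=O(|A(r)||A(s)|)$, and the limit
\[ h=\lim_{r\to\infty}\frac1r\log|A(r)| \]
exists by Fekete's lemma. The ball $B(r)$ lies within $O(1)$ of $A(r)$, so it suffices to prove that $h=0$. We do this in four steps:
\begin{enumerate}
\item Bound $h$ by the entropy of a sum of independent letters.
\item Show that a fixed permutation of the letters changes the sum by an element of small entropy.
\item Compare the entropy of a sum with the entropy of a difference.
\item Combine these estimates.
\end{enumerate}

\subsection{Step 1: Reduction to independent letters}

\begin{prop}\label{prop:iid}
For all $R,n\ge1$ there is a probability measure $\nu$ on $A(R)$ such that a random word $w$ with distribution $\nu^n$ satisfies
\[ hnR\le H(T(w))+O(n). \]
\end{prop}

\begin{proof}
Let $H_0$ be the maximum of $H(T(w))$ over all $\nu$. Let $k$ be a large multiple of $n$, put $J=k^2/n$, and let $z\in A(k^2R)$. By Lemma \ref{lem:sums}(6), the point $z$ is within $O(k^2)$ of the sum of a word of length $k^2$ over $A(R)$. Write this word row by row as a $k\times k$ array, and let $\nu$ be the empirical distribution of its entries.

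Permute the rows, and rotate each row cyclically. Then cut the array into bands of $n$ consecutive rows, and let $u_1,\dots,u_J\in A(R)^n$ be the columns of the bands. We claim that
\begin{equation}\label{eq:code}
d\bigl(z,\,T(u_1)+\dots+T(u_J)\bigr)=O(k^2).
\end{equation}
By Lemma \ref{lem:sums}, permuting the $k$ row sums costs $O(k^2)$, rotating one row costs $O(k)$, and summing one band by columns costs $O(nk)$. All rebracketing costs $O(k^2)$. This proves the claim.

Now choose the permutation and the rotations uniformly and independently. Each $u_j$ is obtained by picking $n$ distinct random rows and one random entry from each. Picking the rows with replacement would give exactly $\nu^n$. So the $u_j$ have a common distribution, within total variation distance $n^2/k$ of $\nu^n$. If $k$ is large in terms of $n$ and $R$, then $H(T(u_j))\le H_0+1$. By concavity of entropy, for some choice of the permutation and rotations, the empirical distribution of the sequence $T(u_1),\dots,T(u_J)$ has entropy at most $H_0+1$.

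There are at most $(J+1)^{|A(R)|^n}\exp(J(H_0+1))$ such sequences, by the method of types \cite[Section 11.1]{CT}. By \eqref{eq:code}, each of them accounts for at most $\exp O(k^2)$ points $z$. Therefore
\[ \log|A(k^2R)|\le J(H_0+1)+|A(R)|^n\log(J+1)+O(k^2). \]
Divide by $J$ and let $k\to\infty$.
\end{proof}

\subsection{Step 2: Permuting the letters}

For $\pi\in\Sym(m)$ and $x\in X^m$, write $\pi x$ for the permuted word, and put
\[ \Theta_\pi(x)=T(x)-T(\pi x). \]

\begin{lemma}\label{lem:colors}
For every $m$ there is a $K_m$ with the following property. For every finitely supported measure $\nu$ on $X$ there is a coloring $\chi:X\to[K_m]$ such that, if $x$ has distribution $\nu^m$, then
\[ H\bigl(\Theta_\pi(x)\mid\chi(x_1),\dots,\chi(x_m)\bigr)=O(m)\qquad\text{for all }\pi\in\Sym(m). \]
\end{lemma}

\begin{proof}
Fix $\pi$. For $S\subset[m]$, let $x'_S$ list the letters $x_i$ with $i\in S$ in the order in which they appear in $\pi x$. Put $g_S=T(x_S)-T(x'_S)$. By Lemma \ref{lem:sums}(4), the functions $\Theta_\pi$ and $g_S$ take values in a ball of radius $O(m^2)$. So the number of their values is bounded independently of $\nu$.

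Lemma \ref{lem:sums}(3), applied to $x$ and to $\pi x$, shows that $\Theta_\pi$ is within $O(m)$ of $g_S+g_{S^c}$. By \eqref{eq:gibbs}, Theorem \ref{thm:entropy} applies with $\Delta=O(m)$. Let $\chi$ be the common refinement of the $m\cdot m!$ colorings obtained as $\pi$ varies.
\end{proof}

We can use the same coloring many times while paying for it only once. This is how the next proposition gains on the cost of sorting.

\begin{prop}\label{prop:permute}
Let $m\ge2$, $\ell\ge1$ and $n=m^\ell$. If $w$ has distribution $\nu^n$, then for every fixed $\sigma\in\Sym(n)$,
\[ H(\Theta_\sigma(w))\le n\log K_m+O(n\ell). \]
\end{prop}

\begin{proof}
Identify $[n]$ with $[m]^\ell$ in lexicographic order. We recall the routing argument of \cite{Benes}. By K\H{o}nig's edge coloring theorem, any permutation of a finite product $P\times Q$ is a composition of three permutations, which change only the $P$-coordinate, the $Q$-coordinate and the $P$-coordinate respectively. By induction, $\sigma=\sigma_{2\ell-1}\cdots\sigma_1$, where each $\sigma_t$ changes only one coordinate of $[m]^\ell$.

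Let $w^{(t)}=\sigma_t\cdots\sigma_1w$, and suppose that $\sigma_t$ changes coordinate $s$. It then preserves each of the $n/m$ lines in direction $s$. Fixing the first $s-1$ coordinates gives a block of consecutive positions. This block is an array with $m$ rows, written row by row, whose columns are such lines. By Lemma \ref{lem:sums}(2) and (5), the sum of any word is within $O(n)$ of the sum of its line sums.

It follows that $T(w^{(t-1)})-T(w^{(t)})$ is within $O(n)$ of a sum of $n/m$ terms $\Theta_\pi(x)$, one for each line. Here $\pi$ is determined by $\sigma$, and $x$ consists of the letters at $m$ distinct fixed positions of $w$. Summing over $t$, we see that $\Theta_\sigma(w)$ is within $O(n\ell)$ of a function of $(2\ell-1)n/m$ such terms.

The colors $\chi(w_1),\dots,\chi(w_n)$ have entropy at most $n\log K_m$. Given them, each term has entropy $O(m)$ by Lemma \ref{lem:colors}. The proposition now follows from \eqref{eq:gibbs}.
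\end{proof}

\subsection{Step 3: Sums and differences}

The next lemma is a form of the sum-difference inequality. We follow Tao's proof \cite{TaoEnt}, which uses only a bounded number of group operations.

\begin{lemma}\label{lem:ruzsa}
If $Z,Z'$ are independent and identically distributed in $X$, then
\[ H(Z+Z')\le\tfrac32H(Z-Z')+O(1). \]
\end{lemma}

\begin{proof}
Put $D=Z-Z'$. Let $(Z_1,Z_1')$ and $(Z_2,Z_2')$ be copies of $(Z,Z')$ that have the same difference and are conditionally independent given it. Let $W=(Z_3,Z_3')$ be a further independent copy. Together the six variables have entropy $6H(Z)-H(D)$. Put
\[ \Sigma=Z_3+Z_3',\qquad U=(Z_3-Z_2',\ Z_1-Z_3',\ Z_2,\ Z_1'). \]
Then $H(U)\le2H(D)+2H(Z)$. Since $Z_1+Z_2'\approx Z_2+Z_1'$, we have
\[ \Sigma\approx(Z_3-Z_2')-(Z_1-Z_3')+Z_2+Z_1', \]
and so $H(\Sigma\mid U)=O(1)$. Also $(U,W)$ determines all six variables up to distance $O(1)$. Therefore
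\begin{align*}
6H(Z)-H(D)&\le H(U,\Sigma)+H(W\mid\Sigma)+O(1)\\
&\le 2H(D)+4H(Z)-H(\Sigma)+O(1).
\end{align*}
This says that $H(\Sigma)\le3H(D)-2H(Z)+O(1)$. Now add the inequality $H(\Sigma)\le2H(Z)$.
\end{proof}

\subsection{Step 4: The growth rate vanishes}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Fix $m\ge2$. Let $R$ be large, put $N=|A(R)|$, and let $n=m^\ell$ satisfy $RN\le n<mRN$. Apply Proposition \ref{prop:iid} to words of length $2n$ to obtain a measure $\nu$. Let $w,w'$ be independent with distribution $\nu^n$. By Lemma \ref{lem:sums}(2), \eqref{eq:gibbs} and Lemma \ref{lem:ruzsa},
\begin{equation}\label{eq:lower}
2hnR\le H(T(w)+T(w'))+O(n)\le\tfrac32H(T(w)-T(w'))+O(n).
\end{equation}

Choose $\sigma$ uniformly among the permutations that minimize the Hamming distance from $\sigma w$ to $w'$. Given $w$, the distribution of $w'$ is invariant under permutations. Hence $\sigma$ is uniform on $\Sym(n)$ and independent of $w$.

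Let $n_a$ and $n'_a$ count the occurrences of the letter $a$ in $w$ and $w'$. The expected Hamming distance from $\sigma w$ to $w'$ is
\[ \frac12\sum_a\E|n_a-n'_a|\le\frac12\sum_a\sqrt{2n\nu(a)}\le\sqrt{nN}\le\frac n{\sqrt R}. \]
Letters have norm $O(R)$. So by Lemma \ref{lem:sums}(1), the expected distance from $T(w)-T(w')$ to $\Theta_\sigma(w)$ is $O(n\sqrt R)$. By \eqref{eq:gibbs} and Proposition \ref{prop:permute},
\begin{align*}
H(T(w)-T(w'))&\le H(\sigma)+H(\Theta_\sigma(w)\mid\sigma)+O(n\sqrt R)\\
&\le n\log n+n\log K_m+O\Bigl(\frac{n\log n}{\log m}\Bigr)+O(n\sqrt R).
\end{align*}
Insert this in \eqref{eq:lower}, divide by $nR$, and let $R\to\infty$. Since $(\log n)/R\to h$, we obtain
\[ 2h\le\tfrac32h+O\Bigl(\frac h{\log m}\Bigr). \]
The implied constant does not depend on $m$, so $h=0$.
\end{proof}

\section{Commutative laws are Euclidean}\label{sec:abelian}

We keep the additive notation, and prove the following case of Theorem \ref{thm:main}.

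\begin{thm}\label{thm:abelian}
If the law is commutative, then there is a quasi-isometry $\psi:X\to\R^n$ that is additive up to bounded error.
\end{thm}

\subsection{Step 1: The asymptotic cones are Lie groups}

\begin{lemma}\label{lem:doubling}
There is an $M$ such that, for all large $r$, the ball $B(r)$ is covered by $M$ balls of radius $r/2$.
\end{lemma}

\begin{proof}
Write $A(R)=\{a_1,\dots,a_N\}$, where $R$ will be chosen shortly, and put $n=\lceil r/R\rceil$. Any $x\in B(r)$ is within $O(n)$ of $T(w)$ for some $w\in A(R)^n$. We sort $w$ by applying Lemma \ref{lem:sums}(3) once for each binary digit of the indices, starting with the last digit. This gives
\[ d(x,\ n_1a_1+\dots+n_Na_N)=O(n\log(2N)+N),\qquad 0\le n_i\le n. \]
Since $h=0$, we can fix $R$ so that the error is at most $r/4$ for all large $r$.

Increasing $j$ by one moves $ja_i$ by $O(R)$. Round each $n_i$ down to a multiple of $\lceil\theta r\rceil$, where $\theta>0$ is small in terms of $N$ and $R$. For large $r$ this moves the sum by at most $r/4$. The number of rounded sums is bounded independently of $r$.
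\end{proof}

Fix a non-principal ultrafilter $\omega$. For a sequence $r_j\to\infty$, let $G$ be the \textit{cone} $\lim_\omega(X,d/r_j,0)$. We denote its metric again by $d$. By Lemma \ref{lem:invariant}, termwise addition makes $G$ an abelian group with a complete invariant metric. The corresponding cone for $\delta$ is geodesic, so the length metric $\hat d$ induced by $d$ satisfies $d\le\hat d\le Ld$.

\begin{lemma}
Every cone $(G,\hat d)$ is isometrically isomorphic to $V/\Lambda$, where $V$ is a finite-dimensional normed space and $\Lambda\subset V$ is a discrete subgroup.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:doubling}, $G$ is doubling, hence proper and finite-dimensional. It is also connected and locally connected. A locally compact group with these properties is a Lie group \cite{MZ}. So the universal cover of $G$ is some $\R^b$, and $\hat d$ lifts to an invariant proper geodesic metric on $\R^b$ that induces the usual topology.

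Such a metric comes from a norm. Indeed, its closed ball $\beta(r)$ is the sum of $k$ copies of $\beta(r/k)$, whose Euclidean diameter tends to $0$ as $k\to\infty$. By the Shapley--Folkman lemma, $\beta(r)$ is convex. It follows that $\beta(r)$ is the dilate $k\cdot\beta(r/k)$, and so $\beta(r)=r\cdot\beta(1)$.
\end{proof}

\subsection{Step 2: The cones contain no tori}

We show that the dimension of $X$ cannot go up as the scale increases.

\begin{Def}
Let $a\ge0$ be an integer. A scale $r>0$, in $X$ or in a cone, is \textit{$a$-spanned} if there are $g_1,\dots,g_a$ of norm at most $r$ such that every $x$ with $\|x\|<r$ is within $r/(2L)$ of a sum
\[ k_1g_1+\dots+k_ag_a,\qquad k_i\in\Z,\quad |k_i|\le4L^2a+1. \]
It is \textit{strongly $a$-spanned} if this holds with $\|g_i\|<r$, for all $x$ with $\|x\|\le r$, and with error $r/(4L)$.
\end{Def}

Let $G$ be the cone along $(r_j)$, and suppose that $\lim_\omega s_j/r_j=t\in(0,\infty)$. There are only finitely many choices of coefficients. So if $s_j$ is $a$-spanned in $X$ for $\omega$-almost all $j$, then $t$ is $a$-spanned in $G$. Conversely, if $t$ is strongly $a$-spanned in $G$, then $s_j$ is $a$-spanned in $X$ for $\omega$-almost all $j$. Otherwise a sequence of badly approximated points would have a badly approximated limit.

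\begin{lemma}\label{lem:spanned}
Let $G=V/\Lambda$ be a cone.
\begin{enumerate}
\item If $\dim V\le a$, then every scale is strongly $a$-spanned.
\item If $\dim V-\rank\Lambda\le a$, then every large scale is strongly $a$-spanned.
\item If $\dim V>a$, then no sufficiently small scale is $a$-spanned.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume $a\ge1$. Take an Auerbach basis $(v_i)$ of $V$, so that the $v_i$ and the coordinate functionals have norm one. Let $g_i$ be the image of $rv_i/(4La)$, and let any remaining $g_i$ be zero. A point with $\|x\|\le r$ has a lift with coordinates at most $Lr$ in absolute value. Rounding them approximates $x$ to within $r/(8L)$.

For (2), do the same in $V/\operatorname{span}\Lambda$. The projection from $G$ to this space has compact kernel, so it preserves $\hat d$ up to an additive constant.

For (3), lift the $g_i$ to vectors of norm at most $Lr$. By Riesz's lemma there is a $v\in V$ of norm $0.9r$ at distance $0.9r$ from their span. For small $r$, the quotient map is an isometry on a ball containing $v$ and all the relevant sums. The image of $v$ is then at $d$-distance at least $0.9r/L$ from each sum.
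\end{proof}

\begin{prop}\label{prop:notori}
In every cone, $\Lambda=0$.
\end{prop}

\begin{proof}
Call $a$ \textit{admissible} if, for every $Q$, there are arbitrarily large $r$ such that all scales in $[r,Qr]$ are $a$-spanned in $X$. For every cone, $\dim V-\rank\Lambda$ is admissible by Lemma \ref{lem:spanned}(2). Let $a$ be the least admissible integer, so that $a\le\dim V-\rank\Lambda$ for every cone.

We claim that all large scales in $X$ are $a$-spanned. Suppose not. Choose $\rho_j\to\infty$ so that all scales in $[\rho_j,j\rho_j]$ are $a$-spanned. Let $\tau_j\ge j\rho_j$ be the infimum of the scales above $\rho_j$ that are not $a$-spanned, and choose such a scale $s_j\in[\tau_j,2\tau_j]$. In the cone along $(s_j)$, every scale $t<1/2$ is $a$-spanned, because $ts_j\in[\rho_j,\tau_j)$ for large $j$. By Lemma \ref{lem:spanned}(3), this cone has $\dim V\le a$. By Lemma \ref{lem:spanned}(1), the scale $s_j$ is then $a$-spanned for $\omega$-almost all $j$, a contradiction.

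By the claim and Lemma \ref{lem:spanned}(3), every cone satisfies $\dim V\le a\le\dim V-\rank\Lambda$.
\end{proof}

\subsection{Step 3: Constructing the isomorphism}

Put $q=4L$ and $P(x)=qx$, so that $P(x+y)\approx P(x)+P(y)$.

\begin{lemma}\label{lem:divide}
There is a map $Q:X\to X$ with $PQ(x)\approx x\approx QP(x)$, with $Q(x+y)\approx Q(x)+Q(y)$, and with
\[ d(Q(x),Q(y))\le\tfrac13d(x,y)+O(1). \]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:notori}, multiplication by $q$ is surjective on every cone, and it expands $d$ by a factor of at least $q/L=4$. Hence, whenever $\|x\|$ is large enough, $\|P(x)\|\ge3\|x\|$, and some $y$ satisfies $d(P(y),x)\le\|x\|/2$. Indeed, a sequence of counterexamples $x_j$ would give a contradiction in the cone along $(\|x_j\|)$.

The first property gives $d(P(x),P(y))\ge3d(x,y)-O(1)$. Let $Q(x)$ be a point $y$ that minimizes $d(P(y),x)$, and put $z=x-P(y)$. If $\|z\|$ is large, choose $y'$ with $d(P(y'),z)\le\|z\|/2$. Then $d(P(y+y'),x)\le\|z\|/2+O(1)$, so minimality forces $\|z\|=O(1)$. Thus $PQ(x)\approx x$. The other claims follow by applying $P$ and using its expansion.
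\end{proof}

Because $Q$ contracts, errors do not accumulate when it is iterated. We use this as in Hyers' stability theorem \cite{Hyers}. Summing geometric series shows that, uniformly in $k$,
\begin{equation}\label{eq:contract}
d(Q^kx,Q^ky)\le3^{-k}d(x,y)+O(1),\qquad Q^k(x+y)\approx Q^kx+Q^ky.
\end{equation}

Let $W$ be the set of sequences $(x_k)_{k\ge0}$ in $X$ with $\sup_kd(Qx_{k+1},x_k)<\infty$, where sequences at bounded distance are identified. Termwise addition makes $W$ a genuine abelian group. It is a $\Z[1/q]$-module, since termwise application of $Q$ inverts multiplication by $q$.

\begin{lemma}\label{lem:ev}
There is a map $\ev:W\to X$ with $\ev(\xi+\zeta)\approx\ev\xi+\ev\zeta$ and $\ev(\xi/q)\approx Q(\ev\xi)$. For every $x\in X$ there is a $\xi_x\in W$ with $\ev\xi_x\approx x$.
\end{lemma}

\begin{proof}
Suppose that $d(Qx_{k+1},x_k)\le C$ for all $k$. Induction on $l$ gives $d(Q^lx_{k+l},x_k)=O(C+1)$ for all $k$ and $l$. By \eqref{eq:contract}, the points $Q^kx_k$ eventually stay in a set of diameter $O(1)$, whatever the value of $C$. Equivalent sequences give the same points up to $O(1)$ for large $k$. Let $\ev\xi$ be one of these points. The two formulas follow from \eqref{eq:contract}. For the last claim take $\xi_x=(P^kx)_k$, for which $C=O(1)$.
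\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $R$ be a large constant. Suppose that $x=\ev\xi$ has $\delta(0,x)>R$. Choose $x'$ on a $\delta$-geodesic from $0$ to $x$ with $\delta(x',x)=R$, and put $s=x-x'\in A(R)$. Then $\ev(\xi-\xi_s)\approx x'$, with an error independent of $R$. If $R$ is large enough, this point is strictly $\delta$-closer to $0$ than $x$ is. We fix such an $R$. By induction:
\begin{itemize}
\item[$(*)$] Every $\xi\in W$ is a sum of at most $\|\ev\xi\|$ elements $\xi_s$ with $s\in A(R)$, and one element $\zeta$ with $\ev\zeta\approx0$.
\end{itemize}

Let $\Gamma=\Z[1/q]^{A(R)}$, and define $\varphi:\Gamma\to X$ by $\varphi(v)=\ev(\sum_sv_s\xi_s)$. This map is additive up to $O(1)$, and its image is coarsely dense by $(*)$. For a suitable constant $c\ge1$, the function $N(v)=\|\varphi(v)\|+c$ is subadditive, and
\[ N(-v)=N(v)+O(1),\qquad N(v/q)\le\tfrac13N(v)+O(1). \]
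Let $\Omega=\{v\in\Gamma:N(\pm v)\le b\}$. We take the constant $b$ so large that $\Omega$ contains $0$, the basis vectors, and all remainders that arise from applying $(*)$ to elements of $\Gamma$. Let $|\cdot|$ be the Minkowski functional of the convex hull of $\Omega$. It is a seminorm on $\R^{A(R)}$, and $(*)$ gives $|v|=O(N(v))$.

We prove the reverse bound. Let $v\in\Omega$, and let $\lambda\in\Z[1/q]\cap(0,1)$. Then $\lambda v=(jv+\lambda'v)/q$, where $0\le j<q$ and $\lambda'\in[0,1)$ has a shorter expansion in base $q$. Thus
\[ N(\lambda v)\le\tfrac13\bigl(qb+N(\lambda'v)\bigr)+O(1), \]
and induction gives $N(\lambda v)=O(1)$ uniformly.

Now suppose that $v\in\Gamma$ and $|v|<1$. By Carath\'eodory's theorem, $v$ is a convex combination of at most $|A(R)|+1$ points of $\Omega$. Approximate the coefficients in $\Z[1/q]\cap[0,1]$ so closely that the remaining vector has coordinates in $[-1,1]$. This writes $v$ as a sum of boundedly many terms $\lambda v'$, with $v'\in\Omega$ and $\lambda\in\Z[1/q]\cap[0,1]$. So $N(v)=O(1)$. For general $v$, take the least $k\ge0$ with $q^k>|v|$. Then
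\[ N(v)\le q^kN(v/q^k)=O(|v|+1). \]

We have shown that $\varphi$ is a quasi-isometry from $(\Gamma,|\cdot|)$ to $X$. The quotient of $\R^{A(R)}$ by the kernel of the seminorm is a normed space $\R^n$. The natural map $\Gamma\to\R^n$ is a homomorphism with dense image that preserves $|\cdot|$. Let $\psi$ be its composition with a quasi-inverse of $\varphi$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: commutators are bounded}\label{sec:commutators}

We return to an arbitrary law, written multiplicatively. By Theorem \ref{thm:abelian}, it remains to prove that the law is commutative. Put $[u,v]=(uv)(vu)\inv$, and say that $u$ and $v$ \textit{commute} if $uv\approx vu$. By Lemma \ref{lem:invariant},
\begin{equation}\label{eq:lipschitz}
d([u,v],[u',v'])\le2d(u,u')+2d(v,v')+O(1),\qquad \|[u,v]\|\le2\|v\|+O(1).
\end{equation}
We will use three rules, each of which is a short computation in groups.
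\begin{itemize}
\item[(a)] If $b$ commutes with $v$, then $[ub,v]\approx[u,v]$ and $[v,ub]\approx[v,u]$.
\item[(b)] If $u'$ and $v'$ both commute with $u$ and $v$, then $[uu',vv']\approx[u,v][u',v']$.
\item[(c)] If $v$ commutes with $a$ and with $u\inv au$, then $[u,v]$ commutes with $a$.
\end{itemize}
We stress that no implied constant below depends on the radii $R,R',R''$ or $t$.

\subsection{Step 1: A central coarse subgroup}

\begin{lemma}\label{lem:centralizer}
There is a constant $c_0$ such that the sets
\[ Z_R=\{z\in X: d(za,az)\le c_0\text{ for all }a\in B(R)\} \]
contain $e$ and have the following property. For every $R$ there is a $D(R)\ge R$ such that every $u\in X$ satisfies $u\approx zb$ for some $z\in Z_R$ and $b\in B(D(R))$.
\end{lemma}

\begin{proof}
Each $u$ defines a map $a\mapsto(u\inv a)u$ from $B(R)$ to $B(R+O(1))$. There are finitely many such maps. Choose $D(R)$ so that each of them is defined by an element of $B(D(R))$. If $u$ and $b$ define the same map, then $z=ub\inv$ commutes with every $a\in B(R)$.
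\end{proof}

Define
\[ Y_R=\{[u,v]:u\in X,\ v\in Z_R\},\qquad Y=\bigcap_RY_R. \]
The set $Y$ contains $[e,e]\approx e$. By (c), every element of $Y$ commutes with every element of $X$. The sets $Y_R$ decrease, and balls are finite. So for every $t$ we have
\begin{equation}\label{eq:stabilize}
Y_R\cap B(t)\subset Y\qquad\text{for all large }R.
\end{equation}

\begin{lemma}\label{lem:subgroup}
For every $R$ there is an $R'$ such that $gy$ is within $O(1)$ of $Y_R$ whenever $g\in Y_{R'}$ and $y\in Y$. Moreover, products of two elements of $Y$ and inverses of elements of $Y$ are within $O(1)$ of $Y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:centralizer} and (a), for every $R$ we have:
\begin{itemize}
\item[$(\dagger)$] Every $g\in Y_{D(R)}$ satisfies $g\approx[u,v]$ for some $u,v\in Z_R$.
\end{itemize}

Take $R'=D(D(R))$. By $(\dagger)$, we have $g\approx[u,v]$ with $u\in Z_{D(R)}$. Choose $R''\ge\max\{\|u\|,\|v\|,D(R)\}$. By $(\dagger)$ again, $y\approx[u',v']$ with $u',v'\in Z_{R''}$. Then $gy\approx[uu',vv']$ by (b). Write $vv'\approx zb$ with $z\in Z_R$ and $\|b\|\le D(R)$. Both $u$ and $u'$ commute with $b$. So (a) gives $gy\approx[uu',z]\in Y_R$, which is the first claim.

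In particular, a product of two elements of $Y$ is within $O(1)$ of every $Y_R$. The same holds for the inverse of an element of $Y$, by $(\dagger)$ and the formula $[u,v]\inv\approx[v,u]$. The second claim now follows from \eqref{eq:stabilize}.
\end{proof}

\subsection{Step 2: Commutators stay near the subgroup}

\begin{prop}\label{prop:near}
There is an $R'$ such that every point of $Y_{R'}$ is within $O(1)$ of $Y$.
\end{prop}

\begin{proof}
We first show that there is a constant $c_1$ with the following property. For every $t$ there is an $R'$ such that
\begin{equation}\label{eq:gap}
g\in Y_{R'}\ \text{ and }\ d(g,Y)\le t\quad\Longrightarrow\quad d(g,Y)\le c_1.
\end{equation}
Let $R$ be large in terms of $t$, and let $R'$ be given by Lemma \ref{lem:subgroup}. Suppose that $g\in Y_{R'}$, $y\in Y$ and $d(g,y)\le t$. Since $y\inv$ is within $O(1)$ of $Y$, we have $gy\inv\approx k$ for some $k\in Y_R$. As $\|k\|\le t+O(1)$, we get $k\in Y$ from \eqref{eq:stabilize}. So $g\approx ky$ is within $O(1)$ of $Y$, which proves \eqref{eq:gap}.

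Enlarge $c_1$ so that $d([e,v],Y)\le c_1$ for all $v$. By \eqref{eq:lipschitz}, there is a constant $c_2$ such that $[u,v]$ moves by at most $c_2$ when $u$ moves along an edge. Apply \eqref{eq:gap} with $t=c_1+c_2$. For $v\in Z_{R'}$, induction along a path from $e$ to $u$ shows that $d([u,v],Y)\le c_1$ for every $u\in X$.
\end{proof}

\subsection{Step 3: Applying the commutative case}

Let $p:X\to Y$ be a nearest point projection, and put $y*y'=p(yy')$. By Lemma \ref{lem:subgroup}, $y*y'\approx yy'$ and $p(y\inv)\approx y\inv$ for all $y,y'\in Y$. We do not know in advance that $Y$ is undistorted in $X$, so we give it a graph structure of its own.

\begin{lemma}\label{lem:graph}
For every $t$ there is a graph of bounded degree with vertex set $Y$ such that:
\begin{enumerate}
\item distinct points at distance at most $t$ are adjacent, and adjacent points are at bounded distance;
\item the operation $*$ is a commutative coarse group law on the component $Y^0$ of $p(e)$.
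\end{enumerate}
\end{lemma}

\begin{proof}
Choose a constant $c_3$ such that, for all $y,y'\in Y$ and $s=p(y\inv y')$,
\[ d(y*y',yy')\le c_3,\qquad d(ys,y')\le c_3,\qquad \|s\|\le d(y,y')+c_3. \]
We may assume that $t$ is large. Join distinct points $y$ and $y'$ if $d(ys,y')\le c_3$ for some $s\in Y\cap B(t+c_3)$. Then (1) holds, and it implies that the degree is bounded.

Suppose that $y$ is joined to $y'$ by means of $s$, and let $g\in Y$. Then $g*y$ is equal or adjacent to $(g*y)*s$. Also $(g*y)*s\approx g*y'$, with a constant independent of $t$. So left multiplication by $g$ is $2$-Lipschitz on the graph when $t$ is large. Likewise, the group axioms and commutativity hold up to one edge, with identity $p(e)$ and inversion $y\mapsto p(y\inv)$. It follows that right multiplications are $4$-Lipschitz.

If $y,y'\in Y^0$, then $y*y'$ is connected to $y*p(e)$, and hence to $y$. Similarly $p(y\inv)$ is connected to $p(y\inv)*y$, and hence to $p(e)$. So $Y^0$ is closed under both operations.
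\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $R'$ as in Proposition \ref{prop:near}. For $v\in Z_{R'}$, put $\varphi_v(u)=p([u,v])$, so that $\varphi_v(u)\approx[u,v]$. We have $[uu',v]\approx u[u',v]u\inv[u,v]$, and $Y$ is central. Therefore
\[ \varphi_v(uu')\approx\varphi_v(u)*\varphi_v(u'). \]
Moreover $\varphi_v(e)\approx p(e)$, and $\varphi_v(u)\approx\varphi_v(u')$ for adjacent $u$ and $u'$. None of these constants depends on $v$. Apply Lemma \ref{lem:graph} with $t$ larger than all of them. Then every $\varphi_v$ maps $X$ into $Y^0$, and is multiplicative up to one edge.

By Theorem \ref{thm:abelian}, there is a quasi-isometry $\psi_0:Y^0\to\R^k$ that is additive up to bounded error. So the maps $f_v=\psi_0\circ\varphi_v$ satisfy
\[ |f_v(uu')-f_v(u)-f_v(u')|\le\Delta \]
for a constant $\Delta$ independent of $v$. Each $f_v$ has finite image by \eqref{eq:lipschitz}. If $u$ maximizes $|f_v|$, then
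\[ 2|f_v(u)|\le|f_v(uu)|+\Delta\le|f_v(u)|+\Delta. \]
Thus $|f_v|\le\Delta$ everywhere. It follows that $\|[u,v]\|$ is bounded uniformly over all $u\in X$ and $v\in Z_{R'}$.

By Lemma \ref{lem:centralizer}, every point of $X$ is within $D(R')+O(1)$ of $Z_{R'}$. So \eqref{eq:lipschitz} bounds all commutators, and the law on $X$ is commutative. Theorem \ref{thm:abelian}, applied now to $X$ itself, completes the proof.
\end{proof}

\end{document}
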